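\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem*{conc}{Conclusion}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem{claim}[prop]{Claim}
\theoremstyle{remark}
\newtheorem*{problem}{Problem}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\cov}{cov}
\newcommand{\w}{\omega}
\newcommand{\subs}{\subseteq}
\newcommand{\sups}{\supseteq}
\newcommand{\restr}{\upharpoonright}
\newcommand{\X}{\mathcal{X}}
\newcommand{\wch}{2^{\aleph_0}<2^{\aleph_1}}
\numberwithin{equation}{section}

\begin{document}
\title{Which S--spaces can be killed gently}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\mathfrak p=\aleph_1$ implies the existence of an S--space, and that $\wch$ implies the existence of a first countable one. Under the P--ideal dichotomy, therefore, S--spaces exist if and only if $\mathfrak p=\aleph_1$. We also build a model of $\wch$ in which every locally compact space of countable spread is hereditarily Lindel\"of and hereditarily separable. So in a theorem of Eisworth, Nyikos, and Shelah, first countability can be dropped and local compactness cannot.
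\end{abstract}
\maketitle

\section{Introduction and Notation}

In \cite{ENS}, Eisworth, Nyikos, and Shelah show that $\wch$ is consistent with the statement that every locally compact, first countable space of countable spread is hereditarily Lindel\"of. In particular, their model has no locally compact first countable S--spaces. (All our spaces are regular and Hausdorff. An S--space is hereditarily separable and not hereditarily Lindel\"of, an L--space is the reverse, and a space has countable spread if its discrete subspaces are countable.) One would like to know which of the two topological hypotheses are needed, and above all whether $\wch$ is compatible with there being no S--spaces at all.

We answer both questions. First countability is not needed: Theorem \ref{MAIN} gives a model of $\wch$ in which every locally compact space of countable spread is hereditarily Lindel\"of, and hereditarily separable as well. Thus both halves of Szentmikl\'ossy's theorem \cite{Sz} on compact S-- and L--spaces can hold together with $\wch$. Local compactness is needed: by Theorem \ref{wdthm}, the inequality $\wch$ implies that there is a first countable S--space.

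For an S--space that need not be first countable, much less suffices. Theorem \ref{towerthm} constructs one from $\mathfrak p=\aleph_1$, which is a consequence of $\wch$. The closest earlier result is Todorcevic's construction from the stronger hypothesis $\mathfrak b=\aleph_1$ \cite{To89}. Todorcevic also proved that there are no S--spaces if the P--ideal dichotomy (PID) holds and $\mathfrak p>\aleph_1$; see \cite{To11}. So under PID our hypothesis is exactly the right one. This settles for S--spaces what Raghavan and Todorcevic \cite{RT} call General Problem 2. It also shows that there are S--spaces in the models known as PFA(S)[S]. Yorioka \cite{Yo} describes that question as one of the main problems about PFA(S), and proves a partial result in the opposite direction. Tall \cite{Ta} had shown that the weaker MA$_{\w_1}$(S)[S] allows S--spaces.

Sections 2 and 3 contain the two constructions. Sections 4 and 5 contain the consistency proof, which follows the plan of \cite{ENS} and can be read on its own. For the standard facts we use about cardinal invariants see \cite{BJ, Bl}, and for those about cardinal functions see \cite{Ju}.

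Both constructions rest on two objects that exist in ZFC. The first is Todorcevic's function $\rho$ \cite{To87}. We use it in the following form. For each $\alpha<\w_1$ there is an increasing sequence of finite sets $F_k(\alpha)$ $(k<\w)$ with union $\alpha+1$, such that $0,\alpha\in F_0(\alpha)$ and
\begin{equation}\label{coh}
\beta\in F_k(\alpha)\Longrightarrow F_k(\beta)=F_k(\alpha)\cap(\beta+1).
\end{equation}
For $\beta\le\alpha$, $\rho(\beta,\alpha)$ is the least $k$ with $\beta\in F_k(\alpha)$. If $\beta>0$, we put
\[
\ell(\beta,\alpha)=\max\bigl(F_{\rho(\beta,\alpha)}(\alpha)\cap\beta\bigr).
\]

\begin{lem}\label{rho}\hfill
\begin{enumerate}
\item If $0<\eta<\alpha\le\beta$ and $\rho(\alpha,\beta)<\rho(\eta,\beta)$, then $\rho(\eta,\alpha)=\rho(\eta,\beta)$ and $\ell(\eta,\alpha)=\ell(\eta,\beta)$.
\item If $\varepsilon<\beta$ and $j<\w$, then $\rho(\eta,\beta)>j$ and $\ell(\eta,\beta)\ge\varepsilon$ for all but finitely many $\eta\in(\varepsilon,\beta)$.
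\end{enumerate}
\end{lem}
\begin{proof}
For (1), apply (\ref{coh}) with $k=\rho(\eta,\beta)-1$ and with $k=\rho(\eta,\beta)$. For (2), take $\eta$ outside $F_k(\beta)$, where $k=\max\{j,\rho(\varepsilon,\beta)\}$.
\end{proof}

The second object is the coloring behind Moore's L--space. By a special case of \cite[Theorem 5.3]{Mo}, there is $c:[\w_1]^2\to2$ with the following property. If $\mathcal A$ is an uncountable family of pairwise disjoint $k$--element subsets of $\w_1$, $B\subs\w_1$ is uncountable, and $\chi\in2^k$, then there are $a\in\mathcal A$ and $x\in B$ such that $\max a<x$ and $c(a(i),x)=\chi(i)$ for all $i<k$. Here $a(i)$ is the $i$th element of $a$.

Let $h(\xi,x)$ be the least $n$ such that $\w\cdot\xi+n<x$ and $c(\w\cdot\xi+n,x)=1$, and let $h(\xi,x)=0$ if there is no such $n$. The letter $\sigma$ will always denote a finite partial function from $\w_1$ to $\w$, and
\[
H_\sigma=\{x<\w_1: x>\xi\text{ and }h(\xi,x)=\sigma(\xi)\text{ for all }\xi\in\dom\sigma\}.
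\]

\begin{defn}
A set $Y\subs\w_1$ is \emph{large at} a limit ordinal $\delta$, with \emph{witness} $\varepsilon<\delta$, if $Y\cap H_\sigma\cap\delta$ is cofinal in $\delta$ whenever $\dom\sigma\subs[\varepsilon,\delta)$.
\end{defn}

\begin{lem}\label{moore}
For every uncountable $X\subs\w_1$ there is an $\varepsilon$ such that $X\cap H_\sigma$ is uncountable whenever $\dom\sigma\subs[\varepsilon,\w_1)$. Consequently $X$ is large at $\delta$, with witness $\varepsilon$, for a club of $\delta$.
\end{lem}
\begin{proof}
Suppose not. Choose $\sigma_\nu$ and $x_\nu\in X$ by recursion on $\nu<\w_1$ so that $X\cap H_{\sigma_\nu}$ is countable, the set
\[
a_\nu=\{\w\cdot\xi+n:\xi\in\dom\sigma_\nu,\ n\le\sigma_\nu(\xi)\}
\]
lies above $x_\mu$ for all $\mu<\nu$, and $x_\nu$ lies above $a_\nu$ and above $X\cap H_{\sigma_\mu}$ for all $\mu\le\nu$. For $x$ above $a_\nu$, a suitable pattern $\chi_\nu$ of values of $c(\cdot,x)$ on $a_\nu$ guarantees $x\in H_{\sigma_\nu}$. We may assume that $|a_\nu|$ and $\chi_\nu$ do not depend on $\nu$. Moore's theorem gives $\nu$ and $\mu$ with $\max a_\nu<x_\mu$ and $x_\mu\in H_{\sigma_\nu}$. The first condition implies $\nu\le\mu$, which contradicts the second.
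\end{proof}

Our S--spaces have underlying set $\Omega=\w_1\setminus\{0\}$. Each has clopen sets $V_\alpha$ with $\alpha\in V_\alpha\subs(0,\alpha]$. Such a space is Hausdorff, locally countable, and not Lindel\"of. In both cases hereditary separability will be deduced from the following property.

\begin{defn}
The sequence $\langle V_\alpha:\alpha\in\Omega\rangle$ is \emph{capturing} if for every uncountable $X\subs\Omega$ there are $\varepsilon<\w_1$ and an uncountable $C\subs\Omega$ such that whenever $\eta\in C$, $\varepsilon\le\xi<\eta$, and $n<\w$, some $x\in X\cap V_\eta$ satisfies $\xi<x<\eta$ and $h(\xi,x)=n$.
\end{defn}

\section{Handling Towers}

In this section we assume $\mathfrak p=\aleph_1$. By Rothberger's theorem there is a tower $\langle A_\alpha:\alpha<\w_1\rangle$. That is, the $A_\alpha$ are infinite subsets of $\w$, decreasing modulo finite sets, and no infinite set is almost contained in all of them. Fix also an independent family $\langle I_\alpha:\alpha<\w_1\rangle$ of subsets of $\w$ and a bijection $n\mapsto((n)_0,(n)_1)$ from $\w$ onto $\w\times\w$. Let
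\[
O_\alpha(k)=\{n<\w: k+(n)_0\notin A_\alpha\text{ or }(n)_1\in I_\alpha\}.
\]
These sets have two properties.
\begin{enumerate}
\item[(O1)] For each $\alpha$ there is an $n_\alpha$ that belongs to $O_\alpha(k)$ for all $k$.
\item[(O2)] If $k<\w$ and $G'\subs G\subs\w_1$ are finite, then there is an $n$ with $\{\alpha\in G:n\in O_\alpha(k)\}=G'$.
\end{enumerate}
For (O1), take $(n_\alpha)_1\in I_\alpha$. For (O2), choose $(n)_0$ so that $k+(n)_0\in\bigcap_{\alpha\in G}A_\alpha$, and choose $(n)_1$ by independence.

For $0<x<\alpha$, let
\[
T(x,\alpha)=\{g: x\le g<\alpha\text{ and }\ell(g,\alpha)<x\}.
\]
This set contains $x$. If $g<g'$ both belong to it, then $\ell(g',\alpha)<g<g'$, so $\rho(g',\alpha)<\rho(g,\alpha)$ and $\ell(g',\alpha)\le\ell(g,\alpha)$. In particular $T(x,\alpha)$ is finite.

\begin{lem}\label{split}
If $0<\delta<\alpha$ and $\ell(\delta,\alpha)<x<\delta$, then $T(x,\alpha)=T(x,\delta)\cup T(\delta,\alpha)$. Moreover $\rho(g,\alpha)=\rho(g,\delta)$ and $\ell(g,\alpha)=\ell(g,\delta)$ for $g\in T(x,\delta)$.
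\end{lem}
\begin{proof}
Every $g\in[x,\delta)$ has $\rho(g,\alpha)>\rho(\delta,\alpha)$. Lemma \ref{rho}(1) therefore gives the second sentence, and also $T(x,\alpha)\cap\delta=T(x,\delta)$. Clearly $T(x,\alpha)\setminus\delta\subs T(\delta,\alpha)$. Conversely, if $g\in T(\delta,\alpha)$ then $\ell(g,\alpha)\le\ell(\delta,\alpha)<x$.
\end{proof}

\begin{defn}
We define $V_\alpha\subs(0,\alpha]$ by recursion on $\alpha\in\Omega$. Put $\alpha$ in $V_\alpha$. For $0<x<\alpha$, the \emph{$\alpha$--governor} of $x$ is the largest $g\in T(x,\alpha)$ with $x\in V_g$; it exists because $x\in V_x$. With this $g$, we declare
\[
x\in V_\alpha\Longleftrightarrow h(\ell(g,\alpha),x)\in O_\alpha(\rho(g,\alpha)).
\]
\end{defn}

The idea is that for $x$ just below $\delta$, a governor below $\delta$ does not depend on $\alpha>\delta$. This lets the tower do its work in the next proposition. Governors at or above $\delta$ are dealt with by Moore's coloring.

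\begin{prop}\label{rect}
If $X\subs\Omega$ is uncountable and $S\subs\Omega$ is stationary, then there are $\alpha\in S$ and $x\in X\cap V_\alpha$ with $x<\alpha$.
\end{prop}
\begin{proof}
Suppose not, and let $\varepsilon$ be given by Lemma \ref{moore}. By pressing down, we may assume that there are $m$ and a finite set $R$ such that every $\alpha\in S$ satisfies $\alpha>\varepsilon$, $\rho(\varepsilon,\alpha)=m$, and $F_m(\alpha)\cap\alpha=R$. Fix $\delta>\max R$ at which $X$ is large with witness $\varepsilon$.

Let $\alpha\in S$ be greater than $\delta$. If $g\in T(\delta,\alpha)$, then $g\notin R$, so $\rho(g,\alpha)>m$ and $\varepsilon\le\ell(g,\alpha)<\delta$. Let $\sigma_\alpha$ be the function with domain $\{\ell(g,\alpha):g\in T(\delta,\alpha)\}$ and constant value $n_\alpha$. There are only countably many possibilities for $\sigma_\alpha$, so it equals a fixed $\sigma$ for all $\alpha$ in an uncountable set $S'\subs S$. The set $Y=X\cap H_\sigma\cap\delta$ is cofinal in $\delta$.

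For $x\in Y$, let $g(x)$ be the $\delta$--governor of $x$, and let
\[
t(x)=\rho(g(x),\delta)+\bigl(h(\ell(g(x),\delta),x)\bigr)_0.
\]
Since $x\le g(x)<\delta$, there are infinitely many ordinals $g(x)$. As $\rho(\cdot,\delta)$ is finite--to--one, the set $\{t(x):x\in Y\}$ is infinite.

Now let $\alpha\in S'$ and $x\in Y$. Since $\ell(\delta,\alpha)\in\dom\sigma$, we have $\ell(\delta,\alpha)<x$, and Lemma \ref{split} applies. If the $\alpha$--governor $g$ of $x$ were in $T(\delta,\alpha)$, we would have $h(\ell(g,\alpha),x)=n_\alpha$, and so $x\in V_\alpha$ by (O1). Hence the $\alpha$--governor of $x$ is $g(x)$. From $x\notin V_\alpha$ and Lemma \ref{split} we get $t(x)\in A_\alpha$. Thus one infinite set is contained in $A_\alpha$ for uncountably many $\alpha$, which is impossible for a tower.
\end{proof}

\begin{cor}
The sequence $\langle V_\alpha:\alpha\in\Omega\rangle$ is capturing.
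\end{cor}
\begin{proof}
Given $X$, take $\varepsilon$ from Lemma \ref{moore}. For $\xi\ge\varepsilon$ and $n<\w$, the set $\{x\in X:x>\xi\text{ and }h(\xi,x)=n\}$ is uncountable. By Proposition \ref{rect}, it meets $V_\eta\cap\eta$ for a club of $\eta$. Intersect these clubs over $n$, and take the diagonal intersection over $\xi$.
\end{proof}

\begin{thm}\label{towerthm}
If $\mathfrak p=\aleph_1$, then there is an S--space.
\end{thm}
\begin{proof}
Give $\Omega$ the zero--dimensional topology generated by the sets $V_\alpha$ and their complements. Let $X\subs\Omega$ be uncountable. Let $M$ be a countable elementary submodel of $H(\aleph_2)$ containing $X$, $h$, and $\langle V_\alpha:\alpha\in\Omega\rangle$, and put $\delta=M\cap\w_1$. We show that $X\cap\delta$ is dense in $X$.

Fix $y\in X\setminus\delta$. Every finite subset of $\w_1$ is contained in a set $F=F_j(\beta)$ with $\delta\in F$. So it suffices, given such an $F$, to find $x\in X\cap\delta$ such that
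\begin{equation}\label{same}
x\in V_\alpha\Longleftrightarrow y\in V_\alpha
\end{equation}
for all non--zero $\alpha\in F$.

Let $\sigma(\zeta)=h(\zeta,y)$ for $\zeta\in F\cap\delta$. The set $X'=X\cap H_\sigma$ belongs to $M$ and contains $y$, so it is uncountable. Take $\varepsilon,C\in M$ as in the definition of capturing for $X'$. By Lemma \ref{rho}(2), there is $\eta\in C\cap\delta$ such that $k=\rho(\eta,\beta)>j$ and $\xi=\ell(\eta,\beta)\ge\varepsilon$. Let
\[
G=(F\setminus\delta)\cup\bigl(F_{k-1}(\beta)\cap(\eta,\delta)\bigr).
\]
By Lemma \ref{rho}(1), $\rho(\eta,\alpha)=k$ and $\ell(\eta,\alpha)=\xi$ for every $\alpha\in G$. Use (O2) to choose $n$ so that for $\alpha\in G$,
\[
n\in O_\alpha(k)\Longleftrightarrow y\in V_\alpha.
\]
Finally, choose $x\in X'\cap V_\eta$ with $\xi<x<\eta$ and $h(\xi,x)=n$.

If $\alpha\in F\cap\delta$, then $\alpha<x<y$, so both sides of (\ref{same}) fail. We prove (\ref{same}) for $\alpha\in G$ by induction on $\alpha$. Note that $\eta\in T(x,\alpha)$.

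\begin{claim}
If $g\in T(x,\alpha)$ and $g>\eta$, then $g\in G$. If moreover $g\ge\delta$, then $\ell(g,\alpha)\in F\cap\delta$.
\end{claim}
\begin{proof}
We have $\rho(g,\alpha)<\rho(\eta,\alpha)=k$, so $g\in F_{k-1}(\alpha)\subs F_{k-1}(\beta)$. This is enough if $g<\delta$. If $g\ge\delta$, then $\alpha\in F$ and $g\in T(\delta,\alpha)$, so $\rho(g,\alpha)\le\rho(\delta,\alpha)\le j$. Hence $g$ and $\ell(g,\alpha)$ lie in $F_j(\alpha)\subs F$, and $\ell(g,\alpha)<x<\delta$.
\end{proof}

Let $g$ be the $\alpha$--governor of $x$. Since $x\in V_\eta$, we have $g\ge\eta$. If $g=\eta$, then $x\in V_\alpha$ if and only if $n\in O_\alpha(k)$, and (\ref{same}) holds by the choice of $n$.

Suppose $g>\eta$. By the claim and the induction hypothesis, $y\in V_g$. So $\ell(g,\alpha)<x<y\le g$, and $g\in T(y,\alpha)$. If $g'\in T(y,\alpha)$ and $g'>g$, then $\ell(g',\alpha)\le\ell(g,\alpha)<x$, so $g'\in T(x,\alpha)$. Then $x\notin V_{g'}$ by the choice of $g$, and $y\notin V_{g'}$ by the claim and the induction hypothesis. Thus $g$ is also the $\alpha$--governor of $y$. Since $\ell(g,\alpha)\in F\cap\delta$ and $x\in H_\sigma$, we have $h(\ell(g,\alpha),x)=h(\ell(g,\alpha),y)$, and (\ref{same}) follows.
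\end{proof}

\begin{cor}\label{pidcor}
Assume PID. Then there are no S--spaces if and only if $\mathfrak p>\aleph_1$.
\end{cor}
\begin{proof}
One direction is Theorem \ref{towerthm}, and the other is Todorcevic's theorem quoted in the introduction.
\end{proof}

The models PFA(S)[S] satisfy PID, $\mathfrak b=\aleph_2$, and $\mathfrak p=\aleph_1$; see \cite{RT}. So they contain S--spaces. Granted a supercompact cardinal, it follows that $\mathfrak b$ cannot replace $\mathfrak p$ in Corollary \ref{pidcor}.

\section{Handling First Countability}

Our aim now is to arrange that the neighborhoods of $y$ are determined by the countably many sets and functions with index at most $y$. To do this we allow every ordinal below $\alpha$ to act as a governor. The proof of Proposition \ref{rect} does not survive this change, and we obtain capturing from the weak diamond instead.

Fix functions $\theta_\alpha:\w\to\w\times2$ $(\alpha<\w_1)$ such that for every finite $G\subs\w_1$ and every $s:G\to\w\times2$, there is an $n$ with $\theta_\alpha(n)=s(\alpha)$ for all $\alpha\in G$. They exist because $(\w\times2)^{\w_1}$ is separable. Order the interval $(0,\alpha)$ by letting $g\prec_\alpha g'$ if $\rho(g,\alpha)<\rho(g',\alpha)$, or if these numbers are equal and $g<g'$. Every element has finitely many $\prec_\alpha$--predecessors.

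\begin{defn}
Given $b\in2^{\w_1}$, we define sets $V_\alpha$ and functions $p_\alpha:\Omega\to\w$ and $e_\alpha:(0,\alpha)\to2$ by recursion on $\alpha<\w_1$. For $x\ge\alpha$, let $p_\alpha(x)=h(\alpha,x)$. For $0<x<\alpha$, let $g$ be the $\prec_\alpha$--first ordinal with $x\in V_g$, and let
\[
(p_\alpha(x),e_\alpha(x))=\theta_\alpha\bigl(p_{\ell(g,\alpha)}(x)\bigr).
\]
Put $V_0=\emptyset$, and for $\alpha>0$ put
\[
V_\alpha=\{\alpha\}\cup\{x\in(0,\alpha):e_\alpha(x)=b(\alpha)\}.
\]
Give $\Omega$ the zero--dimensional topology generated by the sets $V_\alpha$, their complements, and the fibers of the functions $p_\alpha$.
\end{defn}

For $y\in\Omega$ and finite $F\subs y+1$, let $N(y,F)$ be the set of $x\in V_y$ such that $x\notin V_\alpha$ for all $\alpha\in F\cap y$, and $p_\alpha(x)=p_\alpha(y)$ for all $\alpha\in F$.

\begin{lem}\label{base}
The sets $N(y,F)$ form a neighborhood base at $y$. Hence the space is first countable, for every choice of $b$.
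\end{lem}
\begin{proof}
We show by induction on $\alpha$ that $p_\alpha$ and the characteristic function of $V_\alpha$ are constant on some $N(y,F)$. This is clear for $\alpha\le y$. Let $\alpha>y$, and let $g$ be $\prec_\alpha$--first with $y\in V_g$. By induction there is an $N(y,F)$ on which $p_{\ell(g,\alpha)}$ is constant, as are the characteristic functions of the finitely many $V_{g'}$ with $g'\preceq_\alpha g$. Then $p_\alpha$ and $e_\alpha$ are constant on $N(y,F)$.
\end{proof}

\begin{prop}\label{wd}
If $\wch$, then $b$ can be chosen so that the sequence $\langle V_\alpha:\alpha\in\Omega\rangle$ is capturing.
\end{prop}
\begin{proof}
Note first that if $Y_0\cup Y_1$ is large at $\delta$, then so is $Y_0$ or $Y_1$. Indeed, let $\varepsilon$ be a witness for the union. If $Y_0$ is not large at $\delta$, then $Y_0\cap H_\sigma\cap\delta$ is bounded in $\delta$ for some $\sigma$ with $\dom\sigma\subs[\varepsilon,\delta)$. Any ordinal in $(\varepsilon,\delta)$ above $\dom\sigma$ is then a witness for $Y_1$.

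The function $e_\delta$ depends only on $b\restr\delta$. Write $e^s_\delta$ for the function obtained from $s\in2^\delta$. For limit $\delta$, $Y\subs(0,\delta)$, and $s\in2^\delta$, let $\Psi(Y,s)=0$ if $\{x\in Y:e^s_\delta(x)=0\}$ is large at $\delta$, and let $\Psi(Y,s)=1$ otherwise. By the weak diamond theorem of Devlin and Shelah \cite{DS}, there is $b\in2^{\w_1}$ such that for all $X\subs\Omega$ and $t\in2^{\w_1}$, the set
\[
\{\delta:\Psi(X\cap\delta,t\restr\delta)=b(\delta)\}
\]
is stationary. Use this $b$, and let $X$ be uncountable. Taking $t=b$ and applying Lemma \ref{moore}, we see that $X\cap V_\delta$ is large at $\delta$ for stationarily many $\delta$. By pressing down, one $\varepsilon$ is a witness for uncountably many of them.
\end{proof}

\begin{thm}\label{wdthm}
If $\wch$, then there is a first countable, locally countable, zero--dimensional S--space.
\end{thm}
\begin{proof}
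Choose $b$ as in Proposition \ref{wd}. Let $X$, $M$, $\delta$, and $y\in X\setminus\delta$ be as in the proof of Theorem \ref{towerthm}. By Lemma \ref{base}, it suffices to show that $X\cap\delta$ meets $N(y,F)$ whenever $F=F_j(y)$ and $\delta\in F$.

As before, let $\sigma(\zeta)=h(\zeta,y)$ for $\zeta\in F\cap\delta$, and take $\varepsilon,C\in M$ for the uncountable set $X'=X\cap H_\sigma$. Choose $\eta\in C\cap\delta$ with $k=\rho(\eta,y)>j$ and $\xi=\ell(\eta,y)\ge\varepsilon$. This time let $G=F_{k-1}(y)\setminus(\eta+1)$. Then $G\sups F\setminus\delta$, and $\rho(\eta,\alpha)=k$ and $\ell(\eta,\alpha)=\xi$ for all $\alpha\in G$. Choose $n$ so that
\[
\theta_y(n)=(p_y(y),b(y))\quad\text{and}\quad\theta_\alpha(n)=(p_\alpha(y),1-b(\alpha))\text{ for }\alpha\in G\cap y,
\]
and choose $x\in X'\cap V_\eta$ with $\xi<x<\eta$ and $h(\xi,x)=n$.

We show by induction on $\alpha\in G$ that $(p_\alpha(x),e_\alpha(x))=\theta_\alpha(n)$. Suppose $g\prec_\alpha\eta$. If $g<\eta$, then $g\in F_k(\alpha)\cap\eta$, so $g\le\xi<x$ and $x\notin V_g$. If $g>\eta$, then $\rho(g,\alpha)<k$, so $g\in G\cap y$, and $x\notin V_g$ by the induction hypothesis. Thus $\eta$ is the $\prec_\alpha$--first $g$ with $x\in V_g$. Since $p_\xi(x)=h(\xi,x)=n$, the induction step is complete.

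It follows that $x\in V_y$, and that $x$ meets the requirements of $N(y,F)$ for $\alpha\in F\setminus\delta$. It meets those for $\alpha\in F\cap\delta$ because $x\in H_\sigma$.
\end{proof}

\section{Handling Relevant Spaces}

We turn to the consistency result, and assume CH throughout this section. Our forcing is a version of the one in \cite[Section 3]{ENS}, from which we take the notions of promise and safe family. The requirement that new points lie in a prescribed closed set comes from Eisworth's forcing for a single space \cite{Ei}, also used in \cite{DE}. What is new is that conditions (R2) and (R3) below allow us to treat all the spaces at once without first countability.

Say that sets $C_m$ $(m<\w)$ \emph{converge} to a point $z$ if every neighborhood of $z$ contains all but finitely many of them.

\begin{defn}
A space $Z$ with underlying set $\w_1$ is \emph{relevant} if the following hold.
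\begin{enumerate}
\item[(R1)] $Z$ is sequentially compact, hereditarily separable, and not compact.
\item[(R2)] Every non--empty closed subspace has a point of countable character in that subspace.
\item[(R3)] Suppose that $x_m\to z$, and that for each $m$, $\langle C_{m,n}:n<\w\rangle$ is a decreasing sequence of countable sets converging to $x_m$. Then the sets $C_{m,\varphi(m)}$ converge to $z$ for some $\varphi\in\w^\w$.
\end{enumerate}
\end{defn}

For each relevant $Z$, fix a maximal filter of closed sets with empty intersection. It is countably complete, and by CH and (R1) it has size $\aleph_1$. So it is generated by a decreasing sequence of closed sets $B_\gamma$ $(\gamma<\w_1)$, continuous at limits, with $B_0=Z$. Call a set \emph{bounded} if it misses some $B_\gamma$. Every point has a bounded closed neighborhood, and every closed set is either bounded or contains some $B_\gamma$.

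Choose $y_\gamma\in B_\gamma$ of countable character in $B_\gamma$. For limit $\gamma$, choose decreasing open neighborhoods $U(\gamma,n)$ of $y_\gamma$ such that the sets $\cl U(\gamma,n)\cap B_\gamma$ converge to $y_\gamma$. Let $\gamma[n]$ increase to $\gamma$, using the same sequence for all spaces, and put
\[
C(\gamma,n)=U(\gamma,n)\cap B_{\gamma[n]}.
\]
These sets converge to $y_\gamma$ as $n\to\infty$. For if $U$ is an open neighborhood of $y_\gamma$, then the closed sets $(\cl U(\gamma,n)\cap B_{\gamma[n]})\setminus U$ are decreasing and have empty intersection, so one of them is empty.

Let $\X=\{Z_\xi:\xi<\kappa\}$ be a family of relevant spaces. A superscript $\xi$ marks the objects chosen for $Z_\xi$.

\begin{defn}
A \emph{promise} is a pair $(v,f)$ such that $v\subs\kappa$ is finite, $\dom f$ is an uncountable subset of $\w_1$, and $f(\gamma)=\langle f_\xi(\gamma):\xi\in v\rangle$, where $f_\xi(\gamma)$ is an open neighborhood of $y^\xi_\gamma$. A point $x\in\prod_{\xi\in v}Z_\xi$ is \emph{banned} by $(v,f)$ if $x\in\prod_{\xi\in v}f_\xi(\gamma)$ for only countably many $\gamma\in\dom f$. The family $\X$ is \emph{safe} if for every promise $(v,f)$ there is a $\gamma$ such that no point of $\prod_{\xi\in v}B^\xi_\gamma$ is banned by $(v,f)$.
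\end{defn}

Safety has finite character, so there are maximal safe families.

\begin{defn}
A condition $p\in P(\X)$ consists of
\begin{itemize}
\item countable sets $[p]_\xi\subs Z_\xi$ with bounded closure, and ordinals $\eta^p_\xi<\w_1$, such that $[p]_\xi=\emptyset$ and $\eta^p_\xi=0$ for all but countably many $\xi<\kappa$;
\item a countable set $\Phi_p$ of promises.
\end{itemize}
We let $q\le p$ if
\begin{itemize}
\item $[p]_\xi\subs[q]_\xi\subs[p]_\xi\cup B^\xi_{\eta^p_\xi}$ and $\eta^q_\xi\ge\eta^p_\xi$ for all $\xi$;
\item $\Phi_q\sups\Phi_p$, and for each $(v,f)\in\Phi_p$, the set
\[
Y(f,q,p)=\{\gamma\in\dom f:[q]_\xi\setminus[p]_\xi\subs f_\xi(\gamma)\text{ for all }\xi\in v\}
\]
is uncountable and $(v,f\restr Y(f,q,p))\in\Phi_q$.
\end{itemize}
\end{defn}

\begin{lem}\label{good}
Let $p\in P(\X)$, let $D\subs P(\X)$ be dense, and let $v\subs\kappa$ be finite. There is a club of $\gamma$ such that for every $n$, some $q\le p$ in $D$ satisfies $[q]_\xi\setminus[p]_\xi\subs C^\xi(\gamma,n)$ for all $\xi\in v$.
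\end{lem}
\begin{proof}
Otherwise there is a stationary set $S$ of limit ordinals $\gamma$ for which some $n(\gamma)$ is a counterexample. We may assume that $\gamma[n(\gamma)]$ has a constant value $\eta$ on $S$. Extend $p$ to $r$ by raising $\eta^p_\xi$ to at least $\eta$ for $\xi\in v$, and by adding the promise $(v,f)$ given by $f_\xi(\gamma)=U^\xi(\gamma,n(\gamma))$ for $\gamma\in S$. If $q\le r$ is in $D$ and $\gamma\in Y(f,q,r)$, then $q$ contradicts the choice of $n(\gamma)$.
\end{proof}

We refer to \cite[Section 1]{ENS} for total properness and the $\aleph_2$--p.i.c. A totally proper forcing is proper and adds no countable sequences of ground model elements, and every countable subset of its generic filter has a lower bound in that filter. As in \cite[Section 2]{ENS}, the following statement implies both properties for a forcing $P$.
\begin{itemize}
\item[$(\dagger)$] Let $N$ and $N'$ be countable elementary submodels of a large $H(\lambda)$, both containing $P$ and a fixed parameter. Let $\pi:N\to N'$ be an isomorphism that is the identity on $N\cap N'$, and let $p\in N\cap P$. Then there is a decreasing sequence $\langle p_n:n<\w\rangle$ in $N\cap P$, starting with $p$ and meeting every dense open set in $N$, such that all the $p_n$ and $\pi(p_n)$ have a common lower bound.
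\end{itemize}

\begin{thm}
If $\X$ is safe, then $P(\X)$ is totally proper and satisfies the $\aleph_2$--p.i.c.
\end{thm}
\begin{proof}
We verify $(\dagger)$, with $\X$ and the objects chosen above as the parameter. Let $\delta=N\cap\w_1=N'\cap\w_1$ and $J=(N\cup N')\cap\kappa$. Note that $\pi(A)\cap\delta=A\cap\delta$ for every $A\subs\w_1$ in $N$. Also, if $\xi\in N\cap\kappa$ and $\pi(\xi)\in N$, then $\pi(\pi(\xi))=\pi(\xi)$, so $\pi(\xi)=\xi$.

Choose limit ordinals $\gamma_m$ increasing to $\delta$ such that every club in $N$ contains all but finitely many of them. By (R1), we may thin out the sequence so that for each $\xi\in J$, the points $y^\xi_{\gamma_m}$ converge to some $z_\xi\in Z_\xi$. Then $z_\xi\in B^\xi_\gamma$ for all $\gamma<\delta$. Apply (R3) in each $Z_\xi$ with $\xi\in J$, and let $\varphi$ eventually dominate the countably many functions obtained. Then for each $\xi\in J$, the sets
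\[
E^\xi_m=C^\xi(\gamma_m,\varphi(m))\cap\delta
\]
converge to $z_\xi$. Moreover $E^{\pi(\xi)}_m=E^\xi_m$ for $\xi\in N\cap\kappa$.

List the dense open sets in $N$ as $D_n$, and write $N\cap\kappa$ as an increasing union of finite sets $v_n$. We choose increasing integers $m_n$ and conditions $p_{n+1}\le p_n$ in $N\cap D_n$, with $p_0=p$, such that
\begin{equation}\label{blocks}
[p_{n+1}]_\xi\setminus[p_n]_\xi\subs E^\xi_{m_n}\quad\text{for }\xi\in v_n.
\end{equation}
By Lemma \ref{good} and elementarity, $p_{n+1}$ can be found provided only that $m_n$ is large enough.

We use this freedom to keep the promises. By bookkeeping, for each $k$ and each $(v,f)\in\Phi_{p_k}$ we reserve a stage $n\ge k$ with $v\subs v_n$. At that stage, let $f'=f\restr Y(f,p_n,p_k)$. The promise $(v,f')$ is in $N$, so by safety and elementarity it does not ban $\langle z_\xi:\xi\in v\rangle$. Hence there is an $m^*$ such that for uncountably many $\gamma\in\dom f'$,
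\[
E^\xi_m\subs f_\xi(\gamma)\quad\text{for all }m\ge m^*\text{ and }\xi\in v.
\]
The same argument in $N'$ applies to the promise $\pi(v,f')$. We take $m_n$ at least as large as both values of $m^*$.

Now define $q$. For $\xi\in N\cap\kappa$, let
\[
[q]_\xi=[q]_{\pi(\xi)}=\bigcup_{n<\w}[p_n]_\xi=\bigcup_{n<\w}[\pi(p_n)]_{\pi(\xi)}.
\]
By the first paragraph of the proof this is unambiguous. Let $\eta^q_\xi=\delta$ for $\xi\in J$, and let $q$ be trivial outside $J$. If $\xi\in J$ and $U$ is a bounded closed neighborhood of $z_\xi$, then (\ref{blocks}) shows that $[q]_\xi\setminus U$ is contained in $[p_n]_\xi$ or in $[\pi(p_n)]_\xi$ for some $n$. So $[q]_\xi$ has bounded closure.

Let $r$ be one of the conditions $p_k$ or $\pi(p_k)$. For $(v,f)\in\Phi_r$, the set $Y(f,q,r)$ is uncountable, by (\ref{blocks}) and the choice made at the reserved stage. Let $\Phi_q$ consist of all these promises $(v,f)$ and their restrictions $(v,f\restr Y(f,q,r))$. Since $p_k$ places no constraint on coordinates outside $N$, and $\pi(p_k)$ places none on coordinates outside $N'$, the condition $q$ is the required lower bound.
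\end{proof}

\begin{thm}
Let $\X$ be a maximal safe family and let $G\subs P(\X)$ be generic. Then every relevant space $Z$ of the ground model has an uncountable discrete subspace in $V[G]$.
\end{thm}
\begin{proof}
It suffices to find an unbounded $A\subs Z$ whose countable subsets have bounded closure. For then we can recursively choose $a_\nu\in A$ $(\nu<\w_1)$ and bounded neighborhoods $U_\nu$ of $a_\nu$, with $a_\nu$ outside both $\cl\{a_\mu:\mu<\nu\}$ and $\bigcup_{\mu<\nu}U_\mu$. The $a_\nu$ form a discrete subspace.

\begin{claim}\label{ext}
Let $p\in P(\X)$ and let $v\subs\kappa$ be finite. For all large enough $\gamma$ and all $x\in\prod_{\xi\in v}B^\xi_\gamma$, there is $q\le p$ with $x_\xi\in[q]_\xi$ for all $\xi\in v$.
\end{claim}
\begin{proof}
Let $\gamma$ exceed every $\eta^p_\xi$ and witness safety for every promise in $\Phi_p$. Add $x_\xi$ to $[p]_\xi$ for $\xi\in v$. For $(w,f)\in\Phi_p$, extend $x\restr(v\cap w)$ to a point of $\prod_{\xi\in w}B^\xi_\gamma$. That point is not banned by $(w,f)$, so $Y(f,q,p)$ is uncountable, and we can put the required restrictions in $\Phi_q$.
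\end{proof}

Let $A_\xi=\bigcup_{p\in G}[p]_\xi$. If $Z=Z_\xi$, then $A=A_\xi$ works. It is unbounded by the claim, and each of its countable subsets lies in a single $[p]_\xi$.

Suppose $Z\notin\X$, and write $Z=Z_*$. By maximality there is a promise $(v\cup\{*\},f)$, with $v\subs\kappa$, that bans a point of $\prod_{\xi\in v\cup\{*\}}B^\xi_\gamma$ for every $\gamma$. Forgetting the coordinate $*$ gives a promise $(v,f')$, and by density this belongs to $\Phi_p$ for some $p\in G$. Let
\[
A=\{x_*: x\text{ is banned by }(v\cup\{*\},f)\text{ and }x_\xi\in A_\xi\setminus[p]_\xi\text{ for all }\xi\in v\}.
\]
By Claim \ref{ext} and density, $A$ is unbounded.

Suppose that banned points $x^n$ $(n<\w)$ as in the definition of $A$ are such that $\{x^n_*:n<\w\}$ has unbounded closure. This set is in $V$, so its closure contains $y^*_\gamma$ for all large $\gamma$. Take $q\le p$ in $G$ with $x^n_\xi\in[q]_\xi$ for all $n$ and all $\xi\in v$. For each large $\gamma\in Y(f',q,p)$ there is an $n$ with $x^n_*\in f_*(\gamma)$, and then $x^n\in\prod_{\xi\in v\cup\{*\}}f_\xi(\gamma)$. One $n$ works for uncountably many $\gamma$, although $x^n$ is banned. This contradiction completes the proof.
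\end{proof}

\begin{conc}
Under CH, a single totally proper forcing with the $\aleph_2$--p.i.c.\ adds an uncountable discrete subspace to every relevant space.
\end{conc}

\section{The Iteration}

We need one more forcing. By \cite[Section 2]{ENS}, which builds on \cite{AT}, CH implies that there is a totally proper forcing $P(\mathbb I)$ with the $\aleph_2$--p.i.c.\ and the following property. For every P--ideal $\mathcal I$ of countable subsets of $\w_1$ in the ground model, the extension contains an uncountable $B\subs\w_1$ with $[B]^{\aleph_0}\subs\mathcal I$ or $[B]^{\aleph_0}\cap\mathcal I=\emptyset$.

Start with a model $V$ of CH and $2^{\aleph_1}=\aleph_3$, and force with a countable support iteration of length $\w_2$. For limit $\alpha$, the forcing at stage $\alpha$ is $P(\mathbb I)$, and the forcing at stage $\alpha+1$ is $P(\X)$ for a maximal safe family $\X$. At the remaining stages we alternate amoeba forcing and Mathias forcing. Write $V[G_\alpha]$ for the intermediate models and $W$ for the final one.

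We use two facts from \cite[VIII.2]{Sh}. Proper forcings of size $\aleph_1$ satisfy the $\aleph_2$--p.i.c. Over a model of CH, a countable support iteration of length $\w_2$ of forcings with the $\aleph_2$--p.i.c.\ has the $\aleph_2$--c.c., and CH holds at each stage $\alpha<\w_2$. So our iteration is well defined and preserves cardinals, and every subset of $\w_1$ in $W$ appears at a stage below $\w_2$. The amoeba and Mathias reals ensure that in $W$,
\[
\add(\mathcal N)=\mathfrak b=\cov(\mathcal M)=\mathfrak s=2^{\aleph_0}=\aleph_2<2^{\aleph_1}.
\]

\begin{thm}\label{MAIN}
In $W$ we have $\wch$, and every locally compact space of countable spread is hereditarily Lindel\"of and hereditarily separable.
\end{thm}

A one--point compactification of a space of countable spread has countable spread, so we need only consider compact spaces. These are treated in Propositions \ref{hs} and \ref{hl} below.

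The sets $H(\aleph_1)^{V[G_\alpha]}$, for $\alpha<\w_2$, have size $\aleph_1$. They form an increasing chain that is continuous at cofinality $\w_1$ and has union $H(\aleph_1)^W$. Hence, given countably many relations on $H(\aleph_1)^W$, there are arbitrarily large $\alpha$ of cofinality $\w_1$ for which $H(\aleph_1)^{V[G_\alpha]}$ is an elementary substructure. We say that such an $\alpha$ \emph{reflects} these relations. Note that $V[G_{\alpha+1}]$ has the same $H(\aleph_1)$ as $V[G_\alpha]$.

\begin{lem}\label{dich}
In $W$, let $\mathcal A$ be a family of at most $\aleph_1$ countable subsets of $\w_1$. There is an uncountable $B\subs\w_1$ such that either
\begin{enumerate}
\item[(a)] $B$ has finite intersection with every member of $\mathcal A$, or
\item[(b)] every infinite subset of $B$ has infinite intersection with some member of $\mathcal A$.
\end{enumerate}
\end{lem}
\begin{proof}
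Let $\mathcal I$ consist of the countable subsets of $\w_1$ that meet each member of $\mathcal A$ in a finite set. Since $\mathfrak b>\aleph_1$, it is a P--ideal. Take $\alpha$ reflecting $\mathcal I$ with $\mathcal A\in V[G_\alpha]$. Then $\mathcal I\cap V[G_\alpha]$ is a P--ideal in $V[G_\alpha]$, so $P(\mathbb I)$ provides a set $B\in V[G_{\alpha+1}]$. If its countable subsets are in $\mathcal I$, then (a) holds. Otherwise no infinite subset of $B$ belongs to $\mathcal I\cap V[G_\alpha]$. Each initial segment $B\cap\gamma$ is in $V[G_\alpha]$, so by reflection it has no infinite subset in $\mathcal I$ at all. This gives (b).
\end{proof}

\begin{prop}\label{hs}
In $W$, every compact space $K$ of countable spread is hereditarily separable.
\end{prop}
\begin{proof}
Such a space is countably tight, so the closure of a non--separable subspace is non--separable. We may therefore suppose, for a contradiction, that $K$ itself is not separable. Recursively choose increasing countable sets $D_\alpha$ and non--empty open sets $U_\alpha$ $(\alpha<\w_1)$ so that $\cl U_\alpha\cap\cl D_\alpha=\emptyset$, and $D_\alpha$ meets every non--empty finite intersection of sets $\cl U_\beta$ with $\beta<\alpha$.

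No point lies in uncountably many $\cl U_\alpha$. Otherwise, by compactness, some point of $\cl\bigcup_\beta D_\beta$ would do so. By countable tightness that point is in some $\cl D_\beta$, and so it misses $\cl U_\alpha$ for all $\alpha\ge\beta$.

Pick $x_\alpha\in U_\alpha$, and apply Lemma \ref{dich} to the sets $A_\alpha=\{\beta:x_\alpha\in\cl U_\beta\}$. In case (a), the free set lemma for finite set mappings gives an uncountable $B'\subs B$ with $\beta\notin A_\alpha$ for all distinct $\alpha,\beta\in B'$. Then $\{x_\alpha:\alpha\in B'\}$ is an uncountable discrete subspace.

So (b) holds. No finite subset of $K$ meets $\cl U_\beta$ for uncountably many $\beta$. By compactness of $K^{n+1}$, we can therefore find disjoint finite sets $b_n\subs B$ such that no set of $n+1$ points meets $\cl U_\beta$ for every $\beta\in b_n$. Since $\add(\mathcal N)>\aleph_1$, Bartoszy\'nski's slalom theorem gives families $S_n\subs\{A_\alpha\cap b_n:\alpha<\w_1\}$ of size at most $n+1$ such that for each $\alpha$, $A_\alpha\cap b_n\in S_n$ for all but finitely many $n$. By the choice of $b_n$, there is $\beta_n\in b_n\setminus\bigcup S_n$. The infinite set $\{\beta_n:n<\w\}$ has finite intersection with each $A_\alpha$, contradicting (b).
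\end{proof}

\begin{prop}\label{hl}
In $W$, every compact space $K$ of countable spread is hereditarily Lindel\"of.
\end{prop}
\begin{proof}
Suppose not. Then $K$ contains a right--separated sequence $\langle x_\beta:\beta<\w_1\rangle$. Countable spread is preserved by continuous maps, so by complete regularity we may assume that $K\subs[0,1]^{\w_1}$, with $x_\gamma(\gamma)=1$ and $x_\beta(\gamma)=0$ for $\beta>\gamma$. By Proposition \ref{hs}, $K$ is hereditarily separable.

Apply Lemma \ref{dich} to the countable sets $\{\beta:x_\beta(\gamma)\ge2^{-n}\}$, for $\gamma<\w_1$ and $n<\w$, and let $X=\{x_\beta:\beta\in B\}$. In case (a), $X$ would be discrete. So (b) holds, and no sequence from $X$ converges to the zero function. Let $L$ be the set of limits of convergent sequences from $X$, including constant ones.

\begin{claim}\label{Lclaim}\hfill
\begin{enumerate}
\item $K$ satisfies (R3).
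\item $L$ is sequentially closed in $K$ and sequentially compact.
\item If $D\subs L$ is countable and non--empty, then some point of $L$ is a point of countable character in $\cl_KD$.
\end{enumerate}
\end{claim}
\begin{proof}
(1) For each of the $\aleph_1$ basic neighborhoods $U$ of $z$, choose $\varphi_U$ such that $C_{m,\varphi_U(m)}\subs U$ whenever $x_m\in U$. Since $\mathfrak b>\aleph_1$, some $\varphi$ eventually dominates all the $\varphi_U$.

(2) Applying (1) to the tails of convergent sequences from $X$ shows that $L$ is sequentially closed. The cube $[0,1]^{\w_1}$ is sequentially compact because $\mathfrak s>\aleph_1$.

(3) By \v Sapirovski\u\i's theorem, the compact countably tight space $\cl_KD$ has countable $\pi$--character. Being separable, it has a countable $\pi$--base $\mathcal P$, which we order by inclusion. For each $\gamma$ and $n$, the members of $\mathcal P$ on which the $\gamma$th coordinate varies by less than $2^{-n}$ form a dense set. For each $Q\in\mathcal P$, so do the $P$ with $\cl P\subs Q$ or $P\cap Q=\emptyset$. Since $\cov(\mathcal M)>\aleph_1$, some filter meets all these dense sets. Its intersection is a single point $x$, which is a $G_\delta$ and so has countable character in $\cl_KD$. Then $x$ is the limit of a sequence from $D$, and $x\in L$ by (2).
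\end{proof}

A point of $L$ is coded by an $\w$--sequence from $B$, and a basic open set of the cube by a finite object. Convergence of coded points, and of coded countable sets, is absolute between models that contain $B$ and $\langle x_\beta:\beta<\w_1\rangle$. Each part of Claim \ref{Lclaim} says that countable data have a countable witness. For (1) the witness is $\varphi$. For sequential compactness it is a subsequence and its limit. For (3) it is a point $x\in L\cap\cl D$, together with basic neighborhoods $U_n$ of $x$ such that the sets $U_n\cap D$ converge to $x$. By regularity, the $U_n$ then trace a base at $x$ on $\cl D$.

Choose $\alpha$ reflecting these relations, so large that $B$ and $\langle x_\beta:\beta<\w_1\rangle$ are in $V[G_\alpha]$. Let $Z$ be the set of points of $L$ that have a code in $V[G_\alpha]$. In $V[G_{\alpha+1}]$, the space $Z$ has size $\aleph_1$. It is hereditarily separable there, since a left--separated $\w_1$--sequence would remain one in $W$. So its closed subsets are closures of countable sets, and reflection shows that it is sequentially compact and satisfies (R2) and (R3). Finally, $Z$ is not compact: the open sets $\{x:x(\gamma)>0\}$ cover it, and each contains only countably many points of $X$.

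Thus $Z$ is homeomorphic to a relevant space in $V[G_{\alpha+1}]$, and the next step of the iteration gives it an uncountable discrete subspace. In $W$ this is a discrete subspace of $K$. The contradiction proves the proposition, and with it Theorem \ref{MAIN}.
\end{proof}

The paper \cite{ENS} closes with the hope that its methods might settle Kat\v etov's problem: must a compact space with hereditarily normal square be metrizable? Larson and Todorcevic \cite{LT} later proved the consistency of a positive answer by a different method, in a model of $2^{\aleph_0}=2^{\aleph_1}$. Todorcevic \cite{To96} had already eliminated compact L--spaces in random real extensions of models of Martin's Axiom. Theorem \ref{MAIN} eliminates compact S--spaces and compact L--spaces together, and so the argument proposed in \cite{ENS}, which goes back to \cite{GN}, now goes through.

\begin{cor}
In $W$, every locally compact, separable, hereditarily normal space is hereditarily Lindel\"of, and every compact space with hereditarily normal square is metrizable.
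\end{cor}
\begin{proof}
Under $\wch$, Jones's lemma shows that a separable hereditarily normal space has countable spread. This gives the first statement. If $K$ is compact and $K^2$ is hereditarily normal, then $K$ is perfectly normal by Kat\v etov's theorem \cite{Ka}. So $K$ has countable spread, and is separable by Theorem \ref{MAIN}. By the first statement $K^2$ is hereditarily Lindel\"of. Hence the diagonal is a $G_\delta$, and $K$ is metrizable.
\end{proof}

We have not been able to combine the hypothesis of Theorem \ref{towerthm} with the conclusion of Theorem \ref{wdthm}.

\begin{problem}
Does $\mathfrak p=\aleph_1$ imply that there is a first countable S--space?
\end{problem}

By Theorem \ref{MAIN}, one cannot ask for a locally compact example.

\begin{thebibliography}{99}
\bibitem{AT} U.~Abraham and S.~Todorcevic, \emph{Partition properties of $\w_1$ compatible with CH}, Fund. Math. \textbf{152} (1997), 165--181.
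\bibitem{BJ} T.~Bartoszy\'nski and H.~Judah, \emph{Set Theory: On the Structure of the Real Line}, A K Peters, 1995.
\bibitem{Bl} A.~Blass, \emph{Combinatorial cardinal characteristics of the continuum}, Handbook of Set Theory, Springer, 2010, 395--489.
\bibitem{DS} K.~Devlin and S.~Shelah, \emph{A weak version of $\diamondsuit$ which follows from $\wch$}, Israel J. Math. \textbf{29} (1978), 239--247.
\bibitem{DE} A.~Dow and T.~Eisworth, \emph{CH and the Moore--Mr\'owka problem}, arXiv:1409.0579.
\bibitem{Ei} T.~Eisworth, \emph{Totally proper forcing and the Moore--Mr\'owka problem}, Fund. Math. \textbf{177} (2003), 121--137.
\bibitem{ENS} T.~Eisworth, P.~Nyikos, and S.~Shelah, \emph{Gently killing S--spaces}, Israel J. Math. \textbf{136} (2003), 189--220. Section numbers refer to arXiv:math/9812133.
\bibitem{GN} G.~Gruenhage and P.~Nyikos, \emph{Normality in $X^2$ for compact $X$}, Trans. Amer. Math. Soc. \textbf{340} (1993), 563--586.
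\bibitem{Ju} I.~Juh\'asz, \emph{Cardinal Functions in Topology: Ten Years Later}, Math. Centre Tracts 123, Amsterdam, 1980.
\bibitem{Ka} M.~Kat\v etov, \emph{Complete normality of Cartesian products}, Fund. Math. \textbf{35} (1948), 271--274.
\bibitem{LT} P.~Larson and S.~Todorcevic, \emph{Kat\v etov's problem}, Trans. Amer. Math. Soc. \textbf{354} (2002), 1783--1791.
\bibitem{Mo} J.~T. Moore, \emph{A solution to the L space problem}, J. Amer. Math. Soc. \textbf{19} (2006), 717--736.
\bibitem{RT} D.~Raghavan and S.~Todorcevic, \emph{Combinatorial dichotomies and cardinal invariants}, arXiv:1305.5783.
\bibitem{Sh} S.~Shelah, \emph{Proper and Improper Forcing}, 2nd ed., Springer, 1998.
\bibitem{Sz} Z.~Szentmikl\'ossy, \emph{S--spaces and L--spaces under Martin's axiom}, Topology (Budapest, 1978), North--Holland, 1980, 1139--1145.
\bibitem{Ta} F.~D. Tall, \emph{PFA(S)[S] and the Arhangel'ski\u\i--Tall problem}, arXiv:1104.2795.
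\bibitem{To87} S.~Todorcevic, \emph{Partitioning pairs of countable ordinals}, Acta Math. \textbf{159} (1987), 261--294.
\bibitem{To89} S.~Todorcevic, \emph{Partition Problems in Topology}, Contemp. Math. 84, Amer. Math. Soc., 1989.
\bibitem{To96} S.~Todorcevic, \emph{Random set--mappings and separability of compacta}, Topology Appl. \textbf{74} (1996), 265--274.
\bibitem{To11} S.~Todorcevic, \emph{Combinatorial dichotomies in set theory}, Bull. Symbolic Logic \textbf{17} (2011), 1--72.
\bibitem{Yo} T.~Yorioka, \emph{A note on a forcing related to the S--space problem in the extension with a coherent Suslin tree}, Math. Log. Q. \textbf{61} (2015), 169--178.
\end{thebibliography}

\end{document}
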